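\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\skel}{skel}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{classical}{Theorem}
\renewcommand{\theclassical}{\Alph{classical}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[The isoperimetric ratios of convex polytopes]
{The volume of a skeleton of a convex polytope bounds the volumes of all higher skeletons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\zeta_k(P)$ be the total $k$-volume of the $k$-faces of a convex polytope $P\subset\R^d$. Eggleston, Gr\"unbaum and Klee asked in 1964 for which $d,i,j$ the ratio $\zeta_i^{1/i}/\zeta_j^{1/j}$ is bounded. We show that this happens exactly for $i\ge j$. In fact $\sqrt k\,(k!\,\zeta_k)^{1/k}$ is non-increasing in $k$, even for general convex bodies. For consecutive skeletons our inequality is optimal up to an absolute factor among those independent of $d$. The question has the same answer in hyperbolic space, but not in spherical space.

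\vspace{2mm}\noindent Keywords and phrases: convex polytopes, skeletons, isoperimetric ratios, Minkowski's inequality, joints.
\end{abstract}

\maketitle

\section{Preliminaries}

For a convex $d$-polytope $P\subset\R^d$ and $1\le k\le d$, let $\zeta_k(P)$ be the sum of the $k$-volumes of its $k$-faces. Thus $\zeta_d$ is the volume, $\zeta_{d-1}$ the surface area and $\zeta_1$ the total edge length. For $1\le i,j\le d$ put
$$
\rho(d,i,j):=\sup_P\frac{\zeta_i(P)^{1/i}}{\zeta_j(P)^{1/j}} .
$$
The boxes $[0,1]^i\times[0,\eps]^{d-i}$ show that $\rho(d,i,j)=\infty$ for $i<j$. For $i>j$, Eggleston, Gr\"unbaum and Klee obtained the following result in 1964.

\begin{classical}[\cite{EGK}]\label{thmA}
Let $1\le j<i\le d$. Then $\rho(d,i,j)$ is finite if $i=d$, if $i=d-1$, or if $j$ divides $i$.
\end{classical}

They left the other cases open, and Klee \cite{Kl} posed the problem again under the title ``Which isoperimetric ratios are bounded?''. The first case not covered by Theorem~\ref{thmA} is $(d,i,j)=(5,3,2)$. As far as we know, none of the remaining cases has been decided for general polytopes. Dalla and Tamvakis \cite{DT} studied the class of simplicial polytopes. Aberth \cite{Ab} estimated $\rho(3,2,1)$. For the measures of skeletons of convex bodies see \cite{FS,Bu} and the survey \cite{La}, and for recent lower bounds on $\zeta_{d-1}$ and $\zeta_{d-2}$ see \cite{Zw}.

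The natural attempt is to apply the isoperimetric inequality to each $k$-face and to add the results. This counts a $(k-1)$-face once for each $k$-face containing it. For $k=d-1$ the multiplicity is $2$, but for $k\le d-2$ it is unbounded.

Our starting point is a theorem of Abrosimov, Makai, Mednykh, Nikonorov and Rote.

\begin{classical}[\cite{AMMNR}]\label{thmB}
Let $m>k\ge3$. If each of $m$ positive numbers is less than the sum of the others, then they are the facet areas of convex $k$-polytopes of arbitrarily small volume.
\end{classical}

The idea behind Theorem~\ref{thmB} is that the volume is governed by the distribution of the surface area over the normal directions. If the normals gather near a proper linear subspace, then the volume is small. We use this idea in the opposite sense: a $k$-face of large volume has to spend surface area in $k$ independent directions. Such a face can therefore afford to receive only a very small share of some of its facets, provided that it receives enough of the others.

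What remains is to divide each $(k-1)$-face suitably among the $k$-faces containing it. This turns out to be a question about \emph{joints}, i.e., points of $\R^k$ lying on $k$ lines of a given family with independent directions. Their number was bounded for $k=3$ by Guth and Katz \cite{GK}. Zhang \cite{Zh} proved the version with multiplicities for all $k$, Yu and Zhao \cite{YZ} introduced the method of ``handicaps'', and Tang \cite{Ta} used it to prove a dual form of Zhang's theorem. Chao and Yu \cite{CY} applied joints to shadows of set systems, which are combinatorial relatives of our problem. Remark~\ref{credit} specifies what we take from these papers.

\subsection*{Notations.}
The $k$-dimensional Hausdorff measure in Euclidean space $\R^d$, hyperbolic space $\HH^d$ or spherical space $\Sph^d$ is $V_k$. For a convex set $F$, the symbol $\partial F$ always means the \emph{relative} boundary. The \emph{direction space} of $F\subset\R^d$ is the linear subspace parallel to $\aff F$. The unit sphere of a Euclidean vector space $X$ is $S(X)$, and $t_+:=\max\{t,0\}$.

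A \emph{face} of a compact convex set $K$ is a convex subset $F\subset K$ that contains every segment of $K$ whose relative interior meets $F$. The \emph{$k$-skeleton} $\skel_kK$ is the union of the faces of dimension at most $k$. We put $\zeta_k(K):=V_k(\skel_kK)\in[0,\infty]$, which for polytopes agrees with the definition above. Our general reference for convexity is \cite{Sch}.

\section{New Results}

\subsection{Euclidean Space}

Our basic result is an isoperimetric inequality for a family of flat convex sets, in which common parts of the boundaries are counted only once.

\begin{theorem}\label{main}
Let $d\ge k\ge2$, and let $F_1,\dots,F_M\subset\R^d$ be $k$-dimensional compact convex sets with pairwise distinct affine hulls. Then
$$
V_{k-1}\Bigl(\bigcup_{a=1}^M\partial F_a\Bigr)\ge c_k\Bigl(\sum_{a=1}^MV_k(F_a)\Bigr)^{(k-1)/k},
\qquad\text{where } c_k:=\frac{\sqrt\pi\,k}{(k!)^{1/k}} .
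$$
\end{theorem}

This solves the problem of Eggleston, Gr\"unbaum and Klee, with a bound that does not depend on $d$.

\begin{theorem}\label{ratios}
Let $1\le j<i\le d$. Every compact convex set $K\subset\R^d$ satisfies
$$
\bigl(i!\,\zeta_i(K)\bigr)^{1/i}\le\sqrt{j/i}\;\bigl(j!\,\zeta_j(K)\bigr)^{1/j}.
$$
In particular, $\zeta_1\ge\zeta_2^{1/2}\ge\dots\ge\zeta_d^{1/d}$, and $\rho(d,i,j)\le e\,(j/i)^{3/2}$. Hence, for arbitrary $1\le i,j\le d$, the number $\rho(d,i,j)$ is finite if and only if $i\ge j$.
\end{theorem}

The classical isoperimetric constant of $\R^k$ grows like $\sqrt k$, whereas $c_k$ is bounded. This difference cannot be avoided.

\begin{prop}\label{sharp}
Let $\gamma_k$ be the largest number such that $\zeta_{k-1}\ge\gamma_k\,\zeta_k^{(k-1)/k}$ for all convex polytopes of all dimensions $d\ge k$. Then
$$
c_k\le\gamma_k\le e^2\,k^{2/k}\,\frac{\sqrt{k(k+1)}}{k-1}.
$$
For $k\to\infty$ these bounds tend to $e\sqrt\pi=4.81\ldots$ and $e^2=7.38\ldots$. Moreover, $\rho(i,i,j)\ge\frac1{29}(j/i)^{2+1/j}$ for $1\le j<i$.
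\end{prop}

Thus $\sup_d\rho(d,i,j)$ lies between constant multiples of $(j/i)^3$ and $(j/i)^{3/2}$. We do not determine the exact constants.

\subsection{Hyperbolic Space}

\begin{theorem}\label{hyp}
Theorem~\ref{main} holds in $\HH^d$ with $c_k':=\sqrt k/(k!)^{1/k}$ in place of $c_k$. For $1\le j<i\le d$, every compact convex set $K\subset\HH^d$ satisfies
$$
\zeta_i(K)^{1/i}\le\Bigl(\prod_{k=j+1}^i(c_k')^{-1/(k-1)}\Bigr)\zeta_j(K)^{1/j}.
$$
For arbitrary $1\le i,j\le d$, the ratio $\zeta_i^{1/i}/\zeta_j^{1/j}$ is bounded on the compact convex $d$-polytopes in $\HH^d$ if and only if $i\ge j$.
\end{theorem}

\subsection{Spherical Space}

On the sphere even the part of Theorem~\ref{thmA} about divisors fails.

\begin{theorem}\label{sph}
Let $2\le j<i$ and $d\ge2i-j+2$. Then $\zeta_i^{1/i}/\zeta_j^{1/j}$ is unbounded on the convex $d$-polytopes contained in an open hemisphere of $\Sph^d$.
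\end{theorem}

We do not treat the other spherical cases.

\section{Tools: three classical theorems}

Let $F$ be a convex body in a $k$-dimensional Euclidean space. At $V_{k-1}$-almost every $x\in\partial F$ it has a unique outer unit normal, which we denote by $u_F(x)$. We write $h_W$ for the support function of $W$.

\begin{classical}[{Minkowski, see \cite[\S5.1 and Theorem 7.2.1]{Sch}}]\label{mink}
For convex bodies $F,W\subset\R^k$,
$$
\int_{\partial F}h_W(u_F(x))\,dV_{k-1}(x)\ge k\,V_k(W)^{1/k}\,V_k(F)^{(k-1)/k}.
$$
\end{classical}

This is the form in which we use the idea of \cite{AMMNR}. For example, let all normals of $F$ make an angle at most $\eps$ with a hyperplane. Take for $W$ the cylinder of radius $1$ and length $2/\sin\eps$, centred at $0$, with axis orthogonal to that hyperplane. Then $h_W(u_F)\le2$, so for fixed surface area we get $V_k(F)=O(\eps^{1/(k-1)})$. This is the order found in \cite[Lemmas 2 and 4]{AMMNR}. Below we choose a separate body $W$ for each direction space of $k$-faces.

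\begin{classical}[Knaster--Kuratowski--Mazurkiewicz \cite{KKM}]\label{kkm}
Let $C_1,\dots,C_m$ be closed subsets of the simplex
$$
\mathcal A:=\{\alpha\in[0,\infty)^m\mid\alpha_1+\dots+\alpha_m=m\}.
$$
Suppose that each $\alpha\in\mathcal A$ belongs to some $C_p$ with $\alpha_p>0$. Then $C_1\cap\dots\cap C_m\ne\emptyset$.
\end{classical}

The last tool is needed only for $\HH^d$. For $t\in\R^k$, let $t^{(l)}\in\R^{k-1}$ be obtained by deleting the $l$-th coordinate.

\begin{classical}[Loomis--Whitney \cite{LW}, Gagliardo \cite{Ga}]\label{lw}
For $k\ge2$ and measurable $g_1,\dots,g_k\colon\R^{k-1}\to[0,\infty]$,
$$
\int_{\R^k}\prod_{l=1}^kg_l(t^{(l)})^{1/(k-1)}\,dt\le\prod_{l=1}^k\Bigl(\int_{\R^{k-1}}g_l\Bigr)^{1/(k-1)}.
$$
\end{classical}

\section{Proofs for the Euclidean case}

\subsection{Weights and polynomials}

Let $X$ be a Euclidean vector space of dimension $k\ge2$.

\begin{definition}
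A \emph{weight} on $X$ is an even function $r\colon S(X)\to[0,1]$ that is constant outside a finite set. Its \emph{Wulff shape} is the compact convex set
$$
W(r):=\{x\in X\mid|\langle x,u\rangle|\le r(u)\text{ for all }u\in S(X)\}.
$$
Let $\Pi(r)$ be the minimum of $r(u_1)\cdots r(u_k)$ over all linearly independent $u_1,\dots,u_k\in S(X)$, and put
$$
\Phi(r):=\min\bigl\{\Pi(r),\ \pi^{-k/2}\,V_k(W(r))\bigr\}.
$$
\end{definition}

\begin{lemma}\label{greedy}
For each weight $r$ there are an orthonormal basis $e_1,\dots,e_k$ of $X$ and numbers $0\le b_1\le\dots\le b_k$ such that $b_1\cdots b_k\ge\Pi(r)$ and, for each $l$,
$$
r(u)\ge b_l\quad\text{for all }u\in S(X)\setminus\lin\{e_1,\dots,e_{l-1}\}.
$$
\end{lemma}

\begin{proof}
Successively choose $u_l$ to minimize $r$ on $S(X)\setminus\lin\{u_1,\dots,u_{l-1}\}$. Put $b_l:=r(u_l)$, and orthonormalize $u_1,\dots,u_k$ by the Gram--Schmidt process.
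\end{proof}

For a polynomial $f$ on $X$ and a vector $u\ne0$, let $\deg_uf$ be the degree in $t$ of the polynomial $(x,t)\mapsto f(x+tu)$. For a positive integer $N$ let
$$
E_N(r):=\{f\mid\deg_uf\le Nr(u)\text{ for all }u\in S(X)\},
$$
where $f$ runs over the real polynomials on $X$, including $0$. Each of these conditions says that a certain power of the derivative $\partial_u$ annihilates $f$. So $E_N(r)$ is a vector space spanned by homogeneous polynomials. Such spaces are the inverse systems of power ideals, see \cite{AP}. The next lemma connects them with convex geometry.

\begin{lemma}\label{dimension}
For each weight $r$ we have
$$
D:=\limsup_{N\to\infty}N^{-k}\dim E_N(r)\le\Phi(r).
$$
\end{lemma}

\begin{proof}
{\bf 1.} Use coordinates with respect to any basis $u_1,\dots,u_k\in S(X)$. Then each $f\in E_N(r)$ has degree at most $Nr(u_l)$ in the $l$-th variable, so $\dim E_N(r)\le\prod_l(Nr(u_l)+1)$. With the numbers from Lemma~\ref{greedy}, this gives
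\begin{equation}\label{first}
D\le\Pi(r)\le b_1\cdots b_k .
\end{equation}
In particular we may assume that $b_1>0$.

{\bf 2.} Identify $X$ with $\R^k$ by means of $e_1,\dots,e_k$, and let $T$ be the diagonal matrix with entries $\sqrt{b_1},\dots,\sqrt{b_k}$. If the last non-zero coordinate of $u\in S(X)$ is the $l$-th one, then
\begin{equation}\label{Tu}
|Tu|^2\le b_l\le r(u).
\end{equation}
Let $E$ be the complex span of the polynomials $f\circ T^{-1}$, $f\in E_N(r)$, regarded as functions on $\mathbb C^k$. Its complex dimension is $\dim E_N(r)$. For $g\in E$, $u\in S(X)$ and $v:=Tu/|Tu|$ we have $\deg_vg\le Nr(u)$.

We use the Hilbert norm $\|g\|^2:=\int_{\mathbb C^k}|g(z)|^2e^{-\pi|z|^2}\,dV_{2k}(z)$, and put
$$
\psi_N(z):=e^{-\pi|z|^2}\max\{|g(z)|^2\mid g\in E,\ \|g\|=1\}.
$$
The maximum equals $\sum_a|g_a(z)|^2$ for any orthonormal basis $(g_a)$ of $E$. Hence $\int\psi_N=\dim E$, that is,
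\begin{equation}\label{trace}
N^{-k}\dim E_N(r)=\int_{\mathbb C^k}\psi_N(\sqrt N\,z)\,dV_{2k}(z).
\end{equation}

{\bf 3.} Fix $u$ and $v=Tu/|Tu|$. Complete $v$ to an orthonormal basis of $\R^k$, and let $\xi_1=\langle z,v\rangle,\xi_2,\dots,\xi_k$ be the corresponding coordinates of $z\in\mathbb C^k$. The monomials $(\pi^{|\beta|}/\beta!)^{1/2}\xi^\beta$ are orthonormal, and the elements of $E$ involve only those with $\beta_1\le Nr(u)$. Put $s:=\pi|\xi_1|^2$. By the Cauchy--Schwarz inequality, for each $\theta\in(0,1]$,
$$
\psi_N(z)\le e^{-\pi|z|^2}\sum_{\beta_1\le Nr(u)}\frac{\pi^{|\beta|}|\xi^\beta|^2}{\beta!}
=e^{-s}\sum_{0\le a\le Nr(u)}\frac{s^a}{a!}\le\theta^{-Nr(u)}e^{-(1-\theta)s}.
$$
Therefore $\psi_N\le1$ and
\begin{equation}\label{tail}
\psi_N(\sqrt N\,z)\le\Bigl(\theta^{-r(u)}\,e^{-(1-\theta)\pi|\langle z,v\rangle|^2}\Bigr)^N .
\end{equation}
If $\pi|\langle z,v\rangle|^2>r(u)$, then the expression in parentheses is less than $1$ for $\theta<1$ close to $1$. So the integrand in \eqref{trace} tends to $0$ outside the closed set
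$$
\Omega:=\{z\in\mathbb C^k\mid\pi|\langle z,Tu\rangle|^2\le r(u)|Tu|^2\text{ for all }u\in S(X)\}.
$$
Next apply \eqref{tail} with $\theta=1/2$ and $u=v=e_l$, where $|z_l|^2\ge|z|^2/k$. Since $\min\{1,y^N\}\le y$ for $y\ge0$, the integrand is bounded by the integrable function $2e^{-\pi|z|^2/(2k)}$ for all $N$. Dominated convergence outside $\Omega$ and the bound $\psi_N\le1$ on $\Omega$ give $D\le V_{2k}(\Omega)$.

{\bf 4.} Let $z\in\Omega$. By \eqref{Tu} we have $|\langle\sqrt\pi\,Tz,u\rangle|\le r(u)$ for all $u\in S(X)$. Hence the real and the imaginary part of $\sqrt\pi\,Tz$ both lie in $W(r)$. It follows that
\begin{equation}\label{second}
D\le V_{2k}(\Omega)\le\frac{V_k(W(r))^2}{\pi^k\,b_1\cdots b_k}.
\end{equation}
The product of \eqref{first} and \eqref{second} gives $D^2\le\pi^{-k}V_k(W(r))^2$. Together with \eqref{first}, this proves the lemma.
\end{proof}

\subsection{Dividing the common boundary}

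If $Y$ is a $(k-1)$-dimensional linear subspace of a $k$-dimensional linear subspace $X_p\subset\R^d$, then $u_{p,Y}$ denotes either of the two unit vectors of $X_p$ orthogonal to $Y$.

\begin{prop}\label{share}
Let $k\ge2$, let $X_1,\dots,X_m$ be distinct $k$-dimensional linear subspaces of $\R^d$, and let $w_1,\dots,w_m>0$ have sum $1$. Then there are weights $r_p$ on $X_p$ such that
\begin{enumerate}
\item[\rm(i)] $\sum_{p\colon X_p\supset Y}r_p(u_{p,Y})\le1$ for each $(k-1)$-dimensional linear subspace $Y\subset\R^d$, and
\item[\rm(ii)] $\Phi(r_p)\ge w_p/k!$ for each $p$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf 1.} We first turn the subspaces $X_p$ into points of $\R^k$, and their hyperplanes into lines. A generic linear map $B\colon\R^d\to\R^k$ is bijective on each $X_p$. Fix such a map, and let $I_p\colon\R^k\to\R^d$ be the inverse of $B|_{X_p}$. The maps $I_p$ have distinct images, so their adjoints $I_p^*$ are distinct. Hence there is a $c\in\R^d$ for which the points $y_p:=I_p^*c\in\R^k$ are distinct. The kernel of $I_p^*$ is $X_p^\perp$, so $L_p:=I_p^*|_{X_p}$ is a bijection $X_p\to\R^k$. For $x,u\in X_p$ we have $I_pBx=x$, and therefore
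\begin{equation}\label{dual}
\langle y_p,Bx\rangle=\langle c,x\rangle,\qquad\langle L_pu,Bx\rangle=\langle u,x\rangle .
\end{equation}
Let $Y$ be a $(k-1)$-dimensional subspace of some $X_p$. As $B$ is injective on $Y$, the set
$$
\ell_Y:=\{y\in\R^k\mid\langle y,Bx\rangle=\langle c,x\rangle\text{ for all }x\in Y\}
$$
is a line. By \eqref{dual}, for every $q$ with $X_q\supset Y$, this line passes through $y_q$ and has direction $L_qu_{q,Y}$.

{\bf 2.} We define a family of weights depending on a point $\alpha$ of the simplex $\mathcal A$ from Theorem~\ref{kkm}. Let $\lambda_\alpha(Y)$ be the least $\lambda\ge0$ with
$$
\sum_{q\colon X_q\supset Y}(\alpha_q-\lambda)_+\le1,
$$
and put
$$
r_p^\alpha(u):=\bigl(\alpha_p-\lambda_\alpha(X_p\cap u^\perp)\bigr)_+\qquad(u\in S(X_p)).
$$
At most $m-1$ hyperplanes of $X_p$ lie in some other $X_q$. Hence $r_p^\alpha$ is a weight. Property (i) holds for every $\alpha$, and $\alpha_p=0$ implies $\Phi(r_p^\alpha)=0$.

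If each $\alpha_q$ changes by at most $\eps$, then each $\lambda_\alpha(Y)$ changes by at most $\eps$, and $r_p^\alpha$ changes uniformly by at most $2\eps$. So $\Pi(r_p^\alpha)$ is continuous in $\alpha$. The compact sets given by $|\langle x,u\rangle|\le r_p^\alpha(u)+2\eps$, $u\in S(X_p)$, decrease to $W(r_p^\alpha)$ as $\eps\to0$. So $V_k(W(r_p^\alpha))$ is upper semicontinuous in $\alpha$, and the same follows for $\Phi(r_p^\alpha)$.

{\bf 3.} Fix $\alpha\in\mathcal A$ and $N\ge1$. For a real polynomial $Q$ on $\R^k$ of degree at most $N$, put
$$
Q_q(x):=Q(y_q+L_qx)\qquad(x\in X_q).
$$
Suppose that $Q\ne0$. Let $o_q\in\{0,\dots,N\}$ be its order of vanishing at $y_q$, and let $f_q\ne0$ be the homogeneous part of degree $o_q$ of $Q_q$. Choose $p$ so that $o_p-N\alpha_p$ is minimal. We claim that
\begin{equation}\label{claim}
f_p\in E_N(r_p^\alpha).
\end{equation}

Some $\alpha_q$ is at least $1$, so the minimum is not positive, that is, $o_p\le N\alpha_p$. Let $u\in S(X_p)$, and put
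$$
Y:=X_p\cap u^\perp,\qquad\delta:=\deg_uf_p,\qquad\tau:=\alpha_p-\delta/N .
$$
Since $\delta\le o_p$, we have $\tau\ge0$.

Choose affine coordinates $(s,t)\in\R^{k-1}\times\R$ in which $\ell_Y=\{s=0\}$. For $X_q\supset Y$ we have $y_q=(0,t_q)$, with distinct numbers $t_q$. Write $Q=\sum_\beta s^\beta g_\beta(t)$. Let $\mu$ be the least value of $|\beta|$ with $g_\beta\ne0$, and let $g$ be one of the non-zero $g_\beta$ with $|\beta|=\mu$.

Every term $s^\beta(t-t_p)^a$ of total degree $o_p$ in the expansion of $Q$ at $y_p$ has $a\le o_p-\mu$. Since $L_pu$ is parallel to the $t$-axis, this gives $\delta\le o_p-\mu$. Now let $X_q\supset Y$. The expansion of $Q$ at $y_q$ has no term of total degree less than $o_q$. So $g$ vanishes at $t_q$ to order at least
$$
o_q-\mu\ge o_q-o_p+\delta\ge N(\alpha_q-\alpha_p)+\delta=N(\alpha_q-\tau).
$$
As $g\ne0$ and $\deg g\le N$, we obtain $\sum_{q\colon X_q\supset Y}(\alpha_q-\tau)_+\le1$. Hence $\lambda_\alpha(Y)\le\tau$, which means that $\delta\le N(\alpha_p-\lambda_\alpha(Y))\le Nr_p^\alpha(u)$. This proves \eqref{claim}.

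{\bf 4.} For each $q$, choose a linear projection $\mathrm{pr}_q$ of the space of all polynomials on $X_q$ onto $E_N(r_q^\alpha)$ that maps the homogeneous polynomials of each degree into themselves. If $Q\ne0$ and $p$ is as in Step~3, then the homogeneous part of degree $o_p$ of $\mathrm{pr}_pQ_p$ is $f_p\ne0$. So the linear map $Q\mapsto(\mathrm{pr}_1Q_1,\dots,\mathrm{pr}_mQ_m)$ is injective, and
$$
\binom{N+k}{k}\le\sum_{p=1}^m\dim E_N(r_p^\alpha).
$$
Divide by $N^k$ and let $N\to\infty$. By Lemma~\ref{dimension} and Step~2,
$$
\sum_{p\colon\alpha_p>0}\Phi(r_p^\alpha)=\sum_{p=1}^m\Phi(r_p^\alpha)\ge\frac1{k!}\ge\sum_{p\colon\alpha_p>0}\frac{w_p}{k!}.
$$
Thus the closed sets $C_p:=\{\alpha\in\mathcal A\mid\Phi(r_p^\alpha)\ge w_p/k!\}$ satisfy the hypothesis of Theorem~\ref{kkm}. For a common point $\alpha$ of these sets, the weights $r_p^\alpha$ satisfy (i) and (ii).
\end{proof}

\begin{remark}\label{credit}
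The parameters $\alpha_p$ are a continuous version of the handicaps of Yu and Zhao \cite{YZ}, and the expansion along a line in Step~3 follows Zhang \cite{Zh}. After the translation made in Step~1, the bound for $\Pi(r_p)$ is, apart from the explicit constant, essentially Tang's factorisation theorem for lines \cite[Theorem~1]{Ta}. The ingredient added here is the bound for the volume of the Wulff shape, which comes from Lemma~\ref{dimension}. Estimating a dimension by integrating a Bergman function, as in \eqref{trace}, is a standard device, see for example \cite{Be}. If one used only $\Pi(r)$ and the ellipsoid with semi-axes $b_1,\dots,b_k$, which lies in $W(r)$, then Theorem~\ref{main} would follow with a constant of order $1/\sqrt k$.
\end{remark}

Now let $F_1,\dots,F_M$ be as in Theorem~\ref{main}. Let $X_1,\dots,X_m$ be their distinct direction spaces, and let $X_{p(a)}$ be that of $F_a$. The normals $u_{F_a}(x)$ are taken within $\aff F_a$, so they belong to $S(X_{p(a)})$.

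\begin{lemma}\label{overlap}
If the weights $r_p$ satisfy Proposition~\ref{share}\,{\rm(i)}, then for $V_{k-1}$-almost every $x\in\bigcup_a\partial F_a$ we have
$$
\sum_{a\colon x\in\partial F_a}r_{p(a)}(u_{F_a}(x))\le1 .
$$
\end{lemma}

\begin{proof}
For $a\ne b$, the set $\partial F_a\cap\partial F_b$ lies in $H:=\aff F_a\cap\aff F_b$, and $\dim H\le k-1$. It is a null set if $\dim H\le k-2$. It is also a null set if $\dim H=k-1$ and $H$ meets the relative interior of $F_a$ or $F_b$, because then it lies in the relative boundary of a $(k-1)$-dimensional convex set. In the remaining case $H$ supports both $F_a$ and $F_b$ at each of their common boundary points.

Discard these null sets, and also the points at which some normal is not unique. At each remaining point $x$, all $F_a$ with $x\in\partial F_a$ have the same supporting $(k-1)$-plane. If $Y$ is its direction space, then $u_{F_a}(x)=\pm u_{p(a),Y}$. The indices $p(a)$ that occur are distinct, since distinct parallel $k$-planes are disjoint. So (i) applies.
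\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
Put
$$
v_p:=\sum_{a\colon p(a)=p}V_k(F_a),\qquad v:=v_1+\dots+v_m,
$$
and take the weights of Proposition~\ref{share} for $w_p:=v_p/v$. We have $h_{W(r_p)}\le r_p$ on $S(X_p)$ and $V_k(W(r_p))\ge\pi^{k/2}w_p/k!$. So Theorem~\ref{mink} gives
\begin{equation}\label{local}
\int_{\partial F_a}r_{p(a)}(u_{F_a})\,dV_{k-1}\ge c_k\,w_{p(a)}^{1/k}\,V_k(F_a)^{(k-1)/k}.
\end{equation}
We add these inequalities. By Lemma~\ref{overlap} and the subadditivity of $t^{(k-1)/k}$,
$$
V_{k-1}\Bigl(\bigcup_a\partial F_a\Bigr)\ge c_k\sum_{p=1}^m\Bigl(\frac{v_p}{v}\Bigr)^{1/k}v_p^{(k-1)/k}=c_k\,v^{(k-1)/k},
$$
as asserted. \qed

\subsection{Proof of Theorem~\ref{ratios}}\label{proofratios}
Let $2\le k\le d$, and suppose that $\zeta_{k-1}(K)<\infty$. A $k$-dimensional face $F$ of $K$ equals $K\cap\aff F$, and $\partial F\subset\skel_{k-1}K$, see \cite[\S2.1]{Sch}. So Theorem~\ref{main} applies to each finite family of $k$-faces, and bounds its total volume by $(\zeta_{k-1}(K)/c_k)^{k/(k-1)}$. In particular there are only countably many $k$-faces. Also $V_k(\skel_{k-1}K)=0$, since this set has finite $(k-1)$-dimensional measure. Hence
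\begin{equation}\label{step}
\zeta_{k-1}(K)\ge c_k\,\zeta_k(K)^{(k-1)/k},
\end{equation}
and this is trivially true for $\zeta_{k-1}(K)=\infty$ as well.

Put $m_k:=(k!\,\zeta_k(K))^{1/k}$. Multiplied by $(k-1)!$, inequality \eqref{step} reads $m_{k-1}^{k-1}\ge\sqrt\pi\,m_k^{k-1}$. Since $(k/(k-1))^{k-1}<e<\pi$, we get
$$
\sqrt{k-1}\;m_{k-1}\ge\sqrt k\;m_k .
$$
This proves the first assertion. The others follow because $(k!)^{1/k}$ is increasing and lies between $k/e$ and $k$, and because $\rho(d,i,j)=\infty$ for $i<j$. \qed

\subsection{Proof of Proposition~\ref{sharp}}
The bound $\gamma_k\ge c_k$ is \eqref{step}. The regular simplex with $n$ vertices and edge length $\sqrt2$ has
$$
\zeta_k=\binom n{k+1}\frac{\sqrt{k+1}}{k!}\le\frac{n^{k+1}}{(k!)^2}.
$$
For $n=k^2$ we obtain $\zeta_k^{1/k}\le e^2k^{2/k}$ and $\zeta_{k-1}/\zeta_k=\sqrt{k(k+1)}/(k-1)$. The product of these two quantities is an upper bound for $\gamma_k$.

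For $n=i+1$ we have $\zeta_i^{1/i}\ge1/i$. Using $\binom{i+1}{j+1}\le(ei/j)^{j+1}$ and $j+1\le2^j$, we also have
$$
\zeta_j^{1/j}\le\Bigl(\frac{ei}j\Bigr)^{1+1/j}\frac{\sqrt2\,e}{j}\le\frac{29}{j}\Bigl(\frac ij\Bigr)^{1+1/j}.
$$
This gives the bound for $\rho(i,i,j)$. \qed

\section{Proofs for the hyperbolic case}

We use the Beltrami--Klein model, in which $\HH^d$ is the open unit ball of $\R^d$ and convexity has its Euclidean meaning. In this section the measures $V_k$ and $V_{k-1}$ are hyperbolic, while direction spaces and the normals $u_F$ remain Euclidean. We need a substitute for Theorem~\ref{mink}.

\begin{lemma}\label{hyplocal}
Let $r$ be a weight on $X$, and regard the open unit ball of $X$ as $\HH^k$. For each $k$-dimensional compact convex set $F\subset\HH^k$,
$$
\int_{\partial F}r(u_F)\,dV_{k-1}\ge\sqrt k\;\Pi(r)^{1/k}\,V_k(F)^{(k-1)/k}.
$$
\end{lemma}

\begin{proof}
{\bf 1.} Let $e_l$ and $b_l$ be as in Lemma~\ref{greedy}. Parametrize the ball by $t\in\R^k$, putting $x=\sum_lx_le_l$ with
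$$
x_l=\frac{\tanh t_l}{\cosh t_1\cdots\cosh t_{l-1}} .
$$
Let $h_l:=\cosh t_{l+1}\cdots\cosh t_k$ for $0\le l\le k$, where empty products equal $1$. In the hyperboloid model, $x$ corresponds to $(h_0,h_1\sinh t_1,\dots,h_k\sinh t_k)$. By induction on $k$, the metric is $\sum_{l=1}^kh_l^2\,dt_l^2$. So the volume element is $J\,dt$, where $J:=h_1\cdots h_k$.

Let $\nu_1,\dots,\nu_k$ be the components of the hyperbolic unit normal of $\partial F$ in the orthonormal frame $h_l^{-1}\partial/\partial t_l$. The vector $\partial x/\partial t_l$ lies in $\lin\{e_l,\dots,e_k\}$. If $u_F\in\lin\{e_1,\dots,e_{l-1}\}$, then this vector is tangent to $\partial F$, and $\nu_l=0$. Otherwise $r(u_F)\ge b_l$. Hence, almost everywhere on $\partial F$,
\begin{equation}\label{nu}
\sum_{l=1}^kb_l|\nu_l|\le r(u_F)\sum_{l=1}^k|\nu_l|\le\sqrt k\;r(u_F).
\end{equation}

{\bf 2.} Let $g_l(t^{(l)})$ be the sum of the values of $J/h_l$ at the points of $\partial F$ with the given coordinates $t^{(l)}$. By the area formula,
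$$
A_l:=\int_{\partial F}|\nu_l|\,dV_{k-1}=\int_{\R^{k-1}}g_l .
$$
As a function of $t_l$ alone, $J/h_l$ is a constant multiple of $(\cosh t_l)^{l-1}$. Starting at a point of $F$, increase $|t_l|$ until $\partial F$ is reached. This does not decrease $J/h_l$, so $J/h_l\le g_l(t^{(l)})$ on $F$. Since $\prod_{l=1}^k(J/h_l)=J^{k-1}$, Theorem~\ref{lw} yields
$$
V_k(F)^{k-1}\le A_1\cdots A_k .
$$
Now integrate \eqref{nu} and use the inequality between the arithmetic and geometric means:
$$
\sqrt k\int_{\partial F}r(u_F)\,dV_{k-1}\ge\sum_{l=1}^kb_lA_l\ge k\,(b_1\cdots b_k)^{1/k}\,V_k(F)^{(k-1)/k}.
$$
As $b_1\cdots b_k\ge\Pi(r)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{hyp}}
Define $v_p$ and $w_p$ as in Section~\ref{proofmain}, now with hyperbolic volumes, and take the weights $r_p$ from Proposition~\ref{share}. The Euclidean affine hull of $F_a$ meets the model in a $k$-ball. A translation followed by a dilation maps this ball onto the unit ball of $X_{p(a)}$. This map preserves cross-ratios, so it is a hyperbolic isometry, and it does not change Euclidean normals. Since $\Pi(r_p)\ge w_p/k!$, Lemma~\ref{hyplocal} gives \eqref{local} with $c_k'$ in place of $c_k$.

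The Euclidean and the hyperbolic $(k-1)$-dimensional measures have the same null sets in the model, so Lemma~\ref{overlap} remains valid. The summation in Section~\ref{proofmain} now proves the first assertion. As in Section~\ref{proofratios}, we deduce \eqref{step} with $c_k'$. Applying this for $k=j+1,\dots,i$ proves the second assertion. Finally, for $i<j$ the boxes $[0,1/(2d)]^i\times[0,\eps]^{d-i}$ in the model have unbounded ratio as $\eps\to0$. \qed

\section{Proof for the spherical case}

\subsection{Proof of Theorem~\ref{sph}}
{\bf 1.} Put $q:=i-j\ge1$ and $\gamma(t):=(t,t^2,\dots,t^{d-j})$. For $n>d-j$, let $C_n\subset\R^{d-j}$ be the cyclic polytope with vertices $\gamma(1/n),\gamma(2/n),\dots,\gamma(1)$. Since $d-j\ge2(q+1)$, any $q+1$ vertices span a $q$-face of $C_n$, see \cite[\S4.7]{Gr}. By the convergence of Riemann sums,
$$
\lim_{n\to\infty}\frac{\zeta_q(C_n)}{n^{q+1}}=\int_{0<t_0<\dots<t_q<1}V_q\bigl(\conv\{\gamma(t_0),\dots,\gamma(t_q)\}\bigr)\,dt>0 .
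$$
Fix a $j$-simplex $\Delta\subset\R^j$ with $0$ in its interior. Let $\varphi(z):=(z,1)/|(z,1)|$ be the central projection of $\R^d$ onto an open hemisphere of $\Sph^d$. For $R\ge1$, the set
$$
P:=\varphi(R\Delta\times C_n)
$$
is a convex spherical $d$-polytope. Its faces are the images of the products of a face of $R\Delta$ and a face of $C_n$. Below, $a_1,a_2,a_3,a_4$ are positive constants independent of $n$ and $R$, and $n$ is large.

{\bf 2.} For each $q$-face $G$ of $C_n$, the $i$-face $\varphi(R\Delta\times G)$ contains $\varphi(\Delta\times G)$. The map $\varphi$ is bi-Lipschitz on $\Delta\times[0,1]^{d-j}$. Hence
$$
\zeta_i(P)\ge a_1\zeta_q(C_n)\ge a_2n^{q+1}.
$$

{\bf 3.} There are $n$ faces $\varphi(R\Delta\times\{y\})$, where $y$ is a vertex of $C_n$. Each has $j$-volume at most $V_j(\Sph^j)$. Every other $j$-face of $R\Delta\times C_n$ has the form $R\Delta'\times G$ with a proper face $\Delta'$ of $\Delta$. For fixed $n$, its Euclidean $j$-volume is $O(R^{j-1})$, and its distance from $0$ is at least a constant times $R$. The derivative of $\varphi$ at $z$ has norm at most $1/|(z,1)|$. So the image of this face has $j$-volume $O(1/R)$. Choosing $R$ large in terms of $n$, we get $\zeta_j(P)\le a_3n$. Therefore
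$$
\frac{\zeta_i(P)^{1/i}}{\zeta_j(P)^{1/j}}\ge a_4\,n^{(q+1)/i-1/j}=a_4\,n^{(j-1)(i-j)/(ij)},
$$
which tends to infinity with $n$. \qed

\end{document}
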